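\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Cc{\mathcal{C}}
\def\Ec{\mathcal{E}}
\def\Gc{\mathcal{G}}
\def\Hc{\mathcal{H}}
\def\Lc{\mathcal{L}}
\def\Mc{\mathcal{M}}
\def\Oc{\mathcal{O}}
\def\Qc{\mathcal{Q}}
\def\Sc{\mathcal{S}}
\def\eps{\varepsilon}
\def\trans{^{\scriptscriptstyle\intercal}}
\def\dist{\mathrm{dist}}
\def\tr{\mathrm{tr}}
\def\ep{\hbox{ }\hfill$\Box$}

\begin{document}

\title{Regularity of the stopping boundary\\ in controller-and-stopper games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stopping boundary of stationary zero-sum controller-and-stopper games in any dimension $d$, when the controller acts on the drift and on a uniformly elliptic diffusion coefficient. The variational inequality of the game is an obstacle problem for a concave operator, to which the free boundary theory of linear and convex operators does not apply. We prove that its blow-up limits satisfy a sharp reverse Bellman inequality. It follows that Caffarelli's alternative between regular and singular points holds everywhere if some action has the least volatility per unit of gain, and in particular for Pucci's minimal operator. For every rotation invariant concave operator, the blow-ups have mean convex level sets, the boundary has dimension at most $d-1$, and the alternative holds $\Hc^{d-1}$-almost everywhere. For a general game with ellipticity constants $\lambda,\Lambda$, the dimension is at most $d-\lambda/\Lambda$, and under every control the alternative holds almost surely at the point where the game is stopped.
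\end{abstract}

\vspace{3mm}

\noindent {\bf Key words:} Controller-and-stopper game, Hamilton-Jacobi-Bellman Isaacs equation, fully nonlinear obstacle problem, concave operator, free boundary, Hausdorff dimension.

\vspace{3mm}

\noindent {\bf MSC Classification:} 35R35, 35J60, 49N70, 60G40.

\section{Introduction}

The value of an optimal stopping problem solves a variational inequality, and one should stop as soon as the state reaches the set where the value equals the obstacle. For a Brownian motion in $\R^d$ and an infinite horizon, the gap $w$ between the value and the obstacle solves, in the model case,
\begin{equation}\label{classical}
\Delta w \;=\; 1_{\{w>0\}}, \qquad w\geq 0.
\end{equation}
The shape of the stopping region $\{w=0\}$ is described by a theorem of Caffarelli \cite{caf77}, \cite{caf98}. At each point of its boundary, the blow-ups of $w$ are either half-space solutions $\frac12(x\cdot e)_+^2$ or quadratic polynomials. In the first case the point is called regular, and the boundary is smooth near it. In the second case it is called singular, and the stopping region has density zero there. We refer to this statement as \emph{Caffarelli's alternative}. Moreover, the boundary has dimension at most $d-1$.

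In a controller-and-stopper game, the stopper faces an opponent who chooses the drift $b(X_t^\alpha,\alpha_t)$ and the diffusion coefficient $\sigma(X_t^\alpha,\alpha_t)$ of the state, by means of a process $\alpha$ with values in a set $A$. The stopper picks the time $\tau$, and pays the controller
\[
\E\Big[\int_0^\tau e^{-rt}f(X_t^\alpha,\alpha_t)dt+e^{-r\tau}g(X_\tau^\alpha)\Big].
\]
Karatzas and Sudderth \cite{karsud01} solved a game of this kind in dimension one. In higher dimension and on a finite horizon, existence of the value is due to Bayraktar and Huang \cite{bayhua13}, and to Nutz and Zhang \cite{nutzha15} in a non Markovian setting. Choukroun, Cosso and Pham \cite{ccp15} represented the value by a reflected BSDE with nonpositive jumps, and Perninge \cite{per26} obtained a representation by BSDEs with constrained jumps for path-dependent games. The stationary form of the Hamilton-Jacobi-Bellman (HJB) Isaacs equation of \cite{bayhua13}, \cite{ccp15} is
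\begin{equation}\label{HJBI}
\max\Big[rv-\sup_{a\in A}\big(\Lc^a v+f(\cdot,a)\big)\,;\;v-g\Big]\;=\;0,
\end{equation}
where $\Lc^a$ is the generator of the state under the action $a$. These works identify the value $v$. Our concern is the geometry of the stopping region $\{v=g\}$.

At small scales, the gap $w=g-v$ solves in $\{w>0\}$ an equation
\begin{equation}\label{frozenintro}
F(D^2w)\;=\;0,\qquad F(M)\;=\;\min_{a\in A}\big[\tr(\Sigma_aM)-c_a\big],
\end{equation}
where $\Sigma_a=\frac12\sigma\sigma\trans$, and $c_a$ is the rate at which the action $a$ profits from a delay in stopping. The operator $F$ is concave because the two players are opponents. If a single agent controls and stops, then $F$ is convex. Caffarelli's theory was extended to that case by Lee \cite{lee98}, and the singular points were analyzed by Savin and Yu \cite{savyu23}. Convexity of $F$ makes the pure second derivatives of $w$ supersolutions of the linearized equation, and this is how blow-ups are shown to be convex. For concave $F$ they are subsolutions, and the argument breaks down. Thus Figalli and Shahgholian \cite{figsha14} prove $C^{1,1}$ estimates for both classes (see \cite{indmin16} for variable coefficients), but they study the free boundary for convex operators only. Lee and Park \cite{leepar18} point out the same obstruction in the double obstacle problem, and the convexity of global solutions stated by Cao and Li \cite{caoli26} includes concave operators only when $d=2$. As far as we know, for $d\geq3$ the alternative has not been established even for Pucci's minimal operator, and the only available bound on the dimension of the boundary comes from its porosity.

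In this paper we turn the subsolution property to our advantage. Equation \eqref{frozenintro} gives the Bellman inequalities $\tr(\Sigma_aD^2w)\geq c_a$. We prove that every blow-up $U$ also satisfies the \emph{reverse Bellman inequality}
\begin{equation}\label{reverseintro}
\tr(QD^2U)\;\leq\;1\qquad\mbox{ for all } Q\geq0 \mbox{ such that } c_aQ\leq\Sigma_a \mbox{ for every } a\in A.
\end{equation}
The reason is that a rescaling at the supremum of the left side produces a solution of the \emph{linear} problem \eqref{classical}, to which Caffarelli's theorem applies. Combining the direct and the reverse inequalities gives three results, under uniform ellipticity and the usual nondegeneracy condition on the obstacle.
\begin{itemize}
\item If one of the matrices $\Sigma_a/c_a$, $c_a>0$, is smaller than all the others, then Caffarelli's alternative holds at every point (Theorem \ref{ThmLeast}). This settles the case of Pucci's minimal operator in all dimensions.
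\item If $F$ is rotation invariant, then the sum of the $d-1$ smallest eigenvalues of $D^2U$ is nonnegative, so that the level sets of $U$ are mean convex. The stopping boundary has dimension at most $d-1$, and the alternative holds $\Hc^{d-1}$-almost everywhere (Theorem \ref{ThmIso}). No smoothness of $F$ and no restriction on its ellipticity ratio are needed.
\item For an arbitrary set of actions with $\lambda I\leq\Sigma_a\leq\Lambda I$, the stopping boundary has dimension at most $d-\lambda/\Lambda$ (Theorem \ref{ThmDim}).
\end{itemize}

Our last result is probabilistic, and also holds for an arbitrary set of actions. We show that the points where the alternative fails, if there are any, cannot shield the stopping region from the state process. Consequently, whatever the controller does, the game is almost surely not stopped at such a point (Theorem \ref{ThmProba}).

The plan is the following. In Section 2 we state the assumptions and introduce the blow-up limits. Section 3 contains the reverse Bellman inequality and the case of a least volatility. Section 4 deals with the dimension of the boundary and with rotation invariant operators, and Section 5 with the state at the stopping time. Section 6 lists what our results leave aside. The appendices collect the classical theorems that we use, and prove the regularity of flat boundaries in the form needed here.

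\section{Stopping boundary and blow-up limits}

Let $d\geq2$, let $\Oc$ be an open subset of $\R^d$, $A$ a compact metric space, and $r\geq0$. We use the following notation:
\begin{itemize}
\item $M:N=\tr(MN)$ for symmetric matrices, $|M|$ is the operator norm, and $e\otimes e=ee\trans$.
\item $B_\rho(x)$ is the open ball, $B_\rho=B_\rho(0)$, $|E|$ is the Lebesgue measure, and $\Hc^s$ is the Hausdorff measure.
\item $\Mc^+(M)$ and $\Mc^-(M)$ are the maximum and the minimum of $N:M$ over $\lambda I\leq N\leq\Lambda I$.
\item For a continuous function $w\geq0$, we set $\Cc(w)=\{w>0\}$ and $\Sc(w)=\{w=0\}$, and $\Gamma(w)$ is their common boundary in the domain of $w$.
\item $w_{x,\rho}(y)=\rho^{-2}w(x+\rho y)$.
\end{itemize}
The data of the game are functions $b$, $\sigma$, $f$ on $\R^d\times A$, with values in $\R^d$, $\R^{d\times d}$, $\R$, and an obstacle $g$. We put $\Sigma=\frac12\sigma\sigma\trans$ and $\Lc^a\varphi=b(\cdot,a)\cdot D\varphi+\Sigma(\cdot,a):D^2\varphi$, and we assume:

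\vspace{2mm}

\noindent{\bf (HC)}\quad $b$, $\sigma$, $f$ are bounded, continuous, and Lipschitz in $x$ uniformly in $a$, and $g\in C^3(\Oc)$.

\vspace{2mm}

\noindent{\bf (HE)}\quad $\lambda I\leq\Sigma(x,a)\leq\Lambda I$ for all $(x,a)$, where $0<\lambda\leq\Lambda$.

\vspace{2mm}

We fix a continuous viscosity solution $v$ to \eqref{HJBI} in $\Oc$, and set $w=g-v$. The continuation region, the stopping region and the stopping boundary are $\Cc=\Cc(w)$, $\Sc=\Sc(w)$ and $\Gamma=\Gamma(w)$. The rate of gain of the action $a$ is
\[
c(x,a)\;:=\;\Lc^ag(x)-rg(x)+f(x,a).
\]
By \eqref{HJBI}, $\max_ac\geq0$ in the interior of $\Sc$. The nondegeneracy condition asks for a strict inequality on the boundary:

\vspace{2mm}

\noindent{\bf (HN)}\quad $\max_{a\in A}c(x,a)>0$ for all $x\in\Gamma$.

\vspace{2mm}

\noindent Assumptions {\bf (HC)}, {\bf (HE)} and {\bf (HN)} are in force throughout the paper. The arguments of this section are standard for obstacle problems, see \cite{psu12}, \cite{figsha14}. We include them to make clear that convexity of the operator is not used.

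\begin{Lemma}\label{LemC11}
The function $w$ belongs to $C^{1,1}_{loc}(\Oc)\cap C^2(\Cc)$. With $\gamma=c-b\cdot Dw+rw$, it satisfies
\begin{equation}\label{eqw}
\min_{a\in A}\big[\Sigma(x,a):D^2w(x)-\gamma(x,a)\big]\;=\;0,\qquad x\in\Cc(w).
\end{equation}
\end{Lemma}
{\bf Proof.} By \eqref{HJBI}, we have $\min_a[\Lc^aw-rw-c]\leq0$ in $\Oc$, with equality in $\Cc$, in the viscosity sense. A test function touching $w$ from above at a point of $\Sc$ has zero gradient and a nonnegative Hessian. Hence $w$ satisfies both inequalities of Theorem \ref{ThmKS} locally in $\Oc$, and so $w\leq C\,\dist(\cdot,\Sc)^2$ near any compact subset of $\Gamma$. Theorem \ref{ThmEK}, applied in the ball of center $x\in\Cc$ and radius $\dist(x,\Sc)$, then gives $|Dw(x)|\leq C\,\dist(x,\Sc)$ and $|D^2w(x)|\leq C$. The claim follows. \ep

\vspace{3mm}

Fix a constant $K\geq1$. We call \emph{solution of class} $\eta\geq0$ in an open set $G$ any nonnegative function $w\in C^{1,1}_{loc}(G)\cap C^2(\Cc(w))$, with $|D^2w|\leq K$ a.e., which satisfies \eqref{eqw} for some continuous coefficients such that
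\[
\lambda I\leq\Sigma\leq\Lambda I,\qquad|\gamma|\leq K,\qquad\max_{a}\gamma\geq1/K,\qquad\Sigma,\gamma\mbox{ are $\eta$-Lipschitz in }x.
\]
Constants which depend only on $d,\lambda,\Lambda,K$ are called universal. Since $\gamma=c$ on $\Gamma$, the gap $g-v$ is such a solution near any compact subset of $\Gamma$, for suitable $K$ and $\eta$. If $w$ is of class $\eta$, then $w_{x,\rho}$ is of class $\eta\rho$, with the same $K$.

We record three properties of these solutions. First, there is a universal $\kappa>0$ such that, whenever $\overline B_\rho(x)\subset G$,
\begin{equation}\label{nondeg}
\sup_{B_\rho(x)}w\;\geq\;\kappa\rho^2\qquad\mbox{ if }x\in\overline{\Cc(w)}.
\end{equation}
Indeed, for $x\in\Cc(w)$ the function $w-\kappa|\cdot-x|^2$ has a positive maximum on $\overline B_\rho(x)$. If $2\kappa d\Lambda<1/K$, then \eqref{eqw} prevents this maximum from being interior. Next, $Dw$ is Lipschitz. After decreasing $\kappa$, we thus get for $x\in\Gamma(w)$ that
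\begin{equation}\label{ball}
B_\rho(x)\mbox{ contains a ball of radius }\kappa\rho\mbox{ on which }|Dw|\geq\kappa\rho.
\end{equation}
This ball lies in $\Cc(w)$. In particular $\Sc(w)$ has density one at no point of $\Gamma(w)$, and $|\Gamma(w)|=0$. Finally, subtract the equations at $x$ and $x+h\xi$, use an action which is optimal at one of the two points, and let $h\to0$. This gives, in the viscosity sense,
\begin{equation}\label{deriv}
\Mc^+(D^2\partial_\xi w)\geq-C\eta|\xi|,\qquad\Mc^-(D^2\partial_\xi w)\leq C\eta|\xi|\qquad\mbox{ in }\Cc(w).
\end{equation}

A \emph{global solution} is a solution $U$ of class $0$ in $\R^d$, for some $K$, which vanishes at some point. It solves $F(D^2U)=0$ in $\Cc(U)$, for an operator $F$ as in \eqref{frozenintro} with $F(0)<0$. For $x\in\Gamma$, we denote by $\Gc_x$ the set of global solutions for the operator
\[
F_x(M)\;:=\;\min_{a\in A}\big[\Sigma(x,a):M-c(x,a)\big].
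\]

\begin{Remark}\label{RemComp}
{\rm Let $U\in\Gc_x$, and let $G$ be a union of connected components of $\Cc(U)$. Then $U$ and $DU$ vanish on $\partial G$, and so $U1_G\in\Gc_x$. \ep}
\end{Remark}

\begin{Lemma}\label{LemCompact}
Let $w_k$ be solutions of class $\eta_k\to0$ in $B_{R_k}$, $R_k\to\infty$, with the same $K$, each having a zero in $\overline B_1$. Assume that their coefficients at the origin converge uniformly on $A$. Then, along a subsequence, $w_k$ converges in $C^1_{loc}$ to a global solution $U$ for the limit coefficients, and:
\begin{itemize}
\item[\rm(i)] every limit point of a sequence $y_k\in\Gamma(w_k)$ belongs to $\Gamma(U)$;
\item[\rm(ii)] every compact subset of the interior of $\Sc(U)$ lies in $\Sc(w_k)$ for $k$ large;
\item[\rm(iii)] $1_{\Sc(w_k)}\to1_{\Sc(U)}$ in $L^1_{loc}$.
\end{itemize}
\end{Lemma}
{\bf Proof.} Compactness follows from $|D^2w_k|\leq K$. By Theorem \ref{ThmEK}, the convergence holds in $C^2$ on compact subsets of $\Cc(U)$, so the equation passes to the limit. By \eqref{nondeg}, any limit of points of $\overline{\Cc(w_k)}$ belongs to $\overline{\Cc(U)}$. This gives (i) and (ii), and (iii) follows because $|\Gamma(U)|=0$. \ep

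\vspace{3mm}

Let $w$ be a solution, local or global, and let $x\in\Gamma(w)$. A \emph{blow-up} at $x$ is a limit of $w_{x,\rho_k}$ with $\rho_k\to0$. A blow-up at the origin of a blow-up at $x$ is again a blow-up at $x$. We say that $x$ is
\begin{itemize}
\item[1.] \emph{regular}, if some blow-up is a half-space solution $\frac q2(y\cdot e)_+^2$, with $q>0$ and $|e|=1$;
\item[2.] \emph{singular}, if some blow-up is a quadratic polynomial;
\item[3.] \emph{exceptional}, otherwise.
\end{itemize}
We write $\Ec(w)$ for the set of exceptional points, and $\Ec$ when $w=g-v$. We say that Caffarelli's alternative holds at $x$ when $x$ is not exceptional.

\begin{Remark}\label{RemDens}
{\rm By Theorem \ref{ThmFlat}, the regular points form a relatively open subset of $\Gamma(w)$. Near each of them, $\Gamma(w)$ is a $C^{1,\beta}$ hypersurface with $\Cc(w)$ on one side and $\Sc(w)$ on the other. By Lemma \ref{LemCompact}(iii) and the Liouville property in Theorem \ref{ThmEK}, a point is singular if and only if $\Sc(w)$ has lower density zero there. The exceptional points are therefore the points of positive lower density which are not regular. \ep}
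\end{Remark}

\begin{Lemma}\label{LemHalf}
Let $U$ be a global solution which vanishes on $\{y\cdot e\leq0\}$, where $|e|=1$. Then either $U\equiv0$, or $U(y)=\frac q2(y\cdot e-s)_+^2$, where $s\geq0$ and $q>0$ is the unique root of $F(q\,e\otimes e)=0$.
\end{Lemma}
{\bf Proof.} Take $e=e_d$ and a unit vector $\xi\perp e$. The number $\ell=\sup_{y_d>0}\partial_\xi U(y)/y_d$ is at most $K$. Suppose that $\ell>0$, and take a maximizing sequence $y^k$. Rescale $U$ by the factor $y^k_d$ around the projection of $y^k$ on $\{y_d=0\}$. In the limit we get a global solution $\bar U$ with $\partial_\xi\bar U\leq\ell y_d$ in $\{y_d>0\}$, and equality at $e_d$. Points of equality lie in $\Cc(\bar U)$, so they form an open set by \eqref{deriv} and the strong maximum principle. Hence equality holds in the whole half-space, and $\bar U(e_d-t\xi)<0$ for large $t$, which is absurd.

Thus $\partial_\xi U\leq0$ for all $\xi\perp e$, and $U$ depends only on $y_d$. Its second derivative equals $q$ wherever it is positive, and the result follows. \ep

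\vspace{3mm}

For $\delta>0$, let $E_\delta$ be the set of non regular points $x\in\Gamma$ such that $|x|\leq1/\delta$, $B_{2\delta}(x)\subset\Oc$, and $|\Sc\cap B_\rho(x)|\geq\delta|B_\rho|$ for all $\rho\leq\delta$. By Remark \ref{RemDens}, $E_\delta$ is compact and $\Ec=\bigcup_{n\geq1}E_{1/n}$.

\begin{Lemma}\label{LemStab}
Let $x_k\in E_\delta$, $x_k\to x$ and $\rho_k\to0$, and assume that $w_k:=w_{x_k,\rho_k}$ converges to $U\in\Gc_x$. Then every limit point of a sequence $y_k\in(E_\delta-x_k)/\rho_k$ belongs to $\Ec(U)$.
\end{Lemma}
{\bf Proof.} Let $y_k\to y$ along a subsequence. By Lemma \ref{LemCompact}, we have $y\in\Gamma(U)$ and $|\Sc(U)\cap B_\rho(y)|\geq\delta|B_\rho|$ for all $\rho>0$. So $y$ is not singular. If $y$ were regular, then for some $\rho$ the function $U_{y,\rho}$ would be within $\eps_0/2$ of a half-space solution in $B_2$, where $\eps_0$ is the constant of Theorem \ref{ThmFlat}. That theorem would apply to $(w_k)_{y,\rho}$ for large $k$, and $y_k$ would be a regular point of $w_k$. This contradicts the definition of $E_\delta$. \ep

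\section{Reverse Bellman inequality}

In this section we fix $x\in\Gamma$, and we write $\Sigma_a=\Sigma(x,a)$, $c_a=c(x,a)$ and $\bar c=\max_ac_a>0$. Let us introduce the set of symmetric matrices
\[
\Qc_x\;:=\;\big\{Q\geq0\;:\;c_aQ\leq\Sigma_a\mbox{ for all }a\in A\big\}.
\]
Its elements are the nonnegative common lower bounds of the matrices $\Sigma_a/c_a$ with $c_a>0$. The set $\Qc_x$ is convex, it contains $(\lambda/\bar c)I$, and with $Q$ it contains every $Q'$ such that $0\leq Q'\leq Q$.

\begin{Lemma}\label{LemSub}
Let $U$ be a $C^2$ solution to $F_x(D^2U)=0$ in a connected open set $G$, and let $Q\geq0$. If $Q:D^2U$ attains its supremum over $G$, then it is constant.
\end{Lemma}
{\bf Proof.} Write $Q=\sum_j\xi_j\otimes\xi_j$, and set
\[
\psi_h(y)\;=\;h^{-2}\sum_j\big(U(y+h\xi_j)+U(y-h\xi_j)-2U(y)\big).
\]
If the action $a$ is optimal at $y$, then $\Sigma_a:D^2U\geq c_a$ in $G$, with equality at $y$. Hence $\Mc^+(D^2\psi_h(y))\geq\Sigma_a:D^2\psi_h(y)\geq0$. As $h\to0$, $\psi_h$ converges locally uniformly to $\psi=Q:D^2U$. So $\Mc^+(D^2\psi)\geq0$ in the viscosity sense, and the strong maximum principle applies. \ep

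\vspace{3mm}

For convex operators, convexity of global solutions is proved by rescaling at the infimum of a second derivative, see \cite{psu12}, \cite{figsha14}. We rescale instead at the supremum of a trace, and use the linear theory in the limit.

\begin{Theorem}\label{ThmReverse}
For all $U\in\Gc_x$ and $Q\in\Qc_x$, we have
\begin{align}
Q:D^2U&\;\leq\;1\quad\;\;\,\mbox{ in }\Cc(U),\label{reverse}\\
QDU\cdot DU&\;\leq\;2U\quad\mbox{ in }\R^d.\label{gradient}
\end{align}
\end{Theorem}
{\bf Proof.} \emph{Step 1. Rescaling.} Replacing $Q$ by $(1-\eps)Q+\eps(\lambda/\bar c)I$, it is enough to prove \eqref{reverse} when $Q$ is positive definite. Let $m$ be the supremum of $Q:D^2U$ over $\Cc(U)$. It is finite, and we suppose that $m>1$. Take a maximizing sequence $y_k\in\Cc(U)$, and set $\rho_k=\dist(y_k,\Sc(U))$. The functions $U_k=U_{y_k,\rho_k}$ are positive in $B_1$ and vanish at some point of $\partial B_1$. By Lemma \ref{LemCompact}, a subsequence converges to some $\bar U\in\Gc_x$.

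Each compact subset of the open set $G=B_1\cup\Cc(\bar U)$ lies in $\Cc(U_k)$ for large $k$. By Theorem \ref{ThmEK}, the convergence holds in $C^2_{loc}(G)$. Therefore
\[
F_x(D^2\bar U)=0\;\mbox{ and }\;Q:D^2\bar U\leq m\;\mbox{ in }G,\qquad Q:D^2\bar U(0)=m.
\]
By Lemma \ref{LemSub}, $Q:D^2\bar U=m$ in the component of $G$ which contains $B_1$.

\vspace{1mm}

\noindent\emph{Step 2. A linear obstacle problem.} Since $F_x(0)<0$, the function $\bar U$ does not vanish identically in $B_1$. Let $G'$ be a component of $\Cc(\bar U)$ which meets $B_1$, and let $\hat U=\bar U1_{G'}$. By Remark \ref{RemComp} and Step 1, $\hat U$ belongs to $\Gc_x$ and
\[
Q:D^2\hat U\;=\;m\,1_{\{\hat U>0\}}\qquad\mbox{ a.e. in }\R^d.
\]
By Theorem \ref{ThmCaf}, $\hat U$ is convex. So its Hessian $M$ at any point of $G'$ satisfies $M\geq0$, $Q:M=m$ and $F_x(M)=0$. Choose an action $a$ with $\Sigma_a:M=c_a$. Since $M\geq0$ and $M\neq0$, we have $c_a>0$. Then
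\[
c_a\,m\;=\;c_aQ:M\;\leq\;\Sigma_a:M\;=\;c_a,
\]
which contradicts $m>1$. This proves \eqref{reverse}.

\vspace{1mm}

\noindent\emph{Step 3. Gradient bound.} Fix $y$, and assume that $p=DU(y)$ satisfies $Qp\cdot p>0$. The vector $\xi=Qp/\sqrt{Qp\cdot p}$ satisfies $\xi\otimes\xi\leq Q$ by the Cauchy-Schwarz inequality. Thus $\xi\otimes\xi\in\Qc_x$, and $\partial^2_{\xi\xi}U\leq1$ a.e. in $\R^d$. It follows that
\[
0\;\leq\;U(y+t\xi)\;\leq\;U(y)+t\,\xi\cdot p+t^2/2,\qquad t\in\R.
\]
The choice $t=-\xi\cdot p=-\sqrt{Qp\cdot p}$ gives \eqref{gradient}. \ep

\begin{Remark}
{\rm The set $\Qc_x$ cannot be enlarged. If $Q\geq0$ does not belong to $\Qc_x$, then $c_aQe\cdot e>\Sigma_ae\cdot e$ for some action $a$ and some unit vector $e$. The half-space solution $\frac q2(y\cdot e)_+^2$ satisfies $q\,\Sigma_ae\cdot e\geq c_a>0$, and so it violates \eqref{reverse}. \ep}
\end{Remark}

The direct and the reverse inequalities match when some action has the least volatility per unit of gain. We consider the following condition at the point $x$:

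\vspace{2mm}

\noindent{\bf (HL)}\quad There exists $a_0\in A$ with $c(x,a_0)>0$ and $\Sigma(x,a_0)/c(x,a_0)\in\Qc_x$.

\begin{Theorem}\label{ThmLeast}
Assume that {\bf (HL)} holds at $x\in\Gamma$. Then every $U\in\Gc_x$ is convex and solves
\begin{equation}\label{linear}
\Sigma_{a_0}:D^2U\;=\;c_{a_0}1_{\{U>0\}}\qquad\mbox{ a.e. in }\R^d.
\end{equation}
Moreover, exactly one of the following holds:
\begin{itemize}
\item[\rm(i)] $x$ is regular, and $\Gamma$ is a $C^{1,\beta}$ hypersurface near $x$;
\item[\rm(ii)] all blow-ups at $x$ are quadratic polynomials, and $\Sc$ has density zero at $x$.
\end{itemize}
\end{Theorem}
{\bf Proof.} In $\Cc(U)$, the equation gives $\Sigma_{a_0}:D^2U\geq c_{a_0}$, and \eqref{reverse} gives the opposite inequality. This is \eqref{linear}, and $U$ is convex by Theorem \ref{ThmCaf}.

Suppose that some blow-up $U$ at $x$ has $|\Sc(U)|>0$. The set $\Sc(U)$ is convex, so it has positive density at $0\in\Gamma(U)$. By Theorem \ref{ThmCaf} again, some blow-up of $U$ at $0$ is a half-space solution. Hence $x$ is regular. Otherwise $|\Sc(U)|=0$ for all blow-ups, and (ii) follows from Theorem \ref{ThmEK} and Lemma \ref{LemCompact}(iii). \ep

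\begin{Remark}
Volatility uncertainty. {\rm Condition {\bf (HL)} holds when $b$ and $f$ do not depend on $a$, the family $\Sigma(x,\cdot)$ has a least element $\Sigma(x,a_0)$, and $D^2g(x)\leq0$. Indeed, $a_0$ then also maximizes $c(x,\cdot)$. After a change of sign, this is the situation of the holder of an American option with a convex payoff who faces an adverse volatility. The choice $A=\{a:\lambda I\leq a\leq\Lambda I\}$, $\Sigma(x,a)=a$, $b=0$, $r=0$, $g=0$, $f=1$ gives the problem
\[
\Mc^-(D^2w)\;=\;1_{\{w>0\}},\qquad w\geq0.
\]
Its global solutions thus satisfy $\lambda\Delta U=1_{\{U>0\}}$, and Caffarelli's alternative holds for it at every free boundary point, in every dimension. \ep}
\end{Remark}

\section{Dimension of the boundary and almost everywhere regularity}

Without {\bf (HL)}, Theorem \ref{ThmReverse} no longer determines the equation satisfied by the blow-ups. It still yields inequalities in divergence form, which can be integrated. For a global solution $U$, let $N_U(R,\rho)$ be the largest number of disjoint balls of radius $\rho$ centered on $\Gamma(U)\cap B_R$. If $N_U(R,\rho)\leq C\rho^{-s}$ for $\rho\leq1$, then $\Hc^s(\Gamma(U)\cap B_R)<\infty$. Such estimates are transferred to $\Gamma$ by Federer's blow-up argument.

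\begin{Lemma}\label{LemFed}
Let $s>0$ and $\Gamma'\subset\Gamma$.
\begin{itemize}
\item[\rm(i)] If $\Hc^s(\Gamma(U))=0$ for all $x\in\Gamma'$ and $U\in\Gc_x$, then $\Hc^s(\Gamma')=0$.
\item[\rm(ii)] If $\Hc^s(\Ec(U))=0$ for all $x\in\Gamma'$ and $U\in\Gc_x$, then $\Hc^s(\Ec\cap\Gamma')=0$.
\end{itemize}
\end{Lemma}
{\bf Proof.} We prove (ii). Suppose that $E=E_\delta\cap\Gamma'$ has positive $\Hc^s$ measure for some $\delta$. By Theorem \ref{ThmGMT}(i), there exist $x\in E$ and $\rho_k\to0$ such that the sets $E_k=\overline B_1\cap(E-x)/\rho_k$ satisfy $\inf_k\Hc^s_\infty(E_k)>0$. We may assume that $w_{x,\rho_k}\to U\in\Gc_x$. The limit points of the sets $E_k$ form a compact set $Z$, which lies in $\Ec(U)$ by Lemma \ref{LemStab}. So $Z$ is covered by finitely many open balls whose radii $r_i$ have an arbitrarily small sum $\sum r_i^s$. These balls also cover $E_k$ for large $k$, a contradiction. The proof of (i) is the same, with $E=\Gamma'$ and Lemma \ref{LemCompact}(i). \ep

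\subsection{General games}

\begin{Theorem}\label{ThmDim}
The Hausdorff dimension of $\Gamma$ is at most $d-\lambda/\Lambda$.
\end{Theorem}
{\bf Proof.} Let $x\in\Gamma$ and $U\in\Gc_x$. Choose $a$ with $c_a=\bar c$, and set $P=\Sigma_a/\bar c$. Then $P:D^2U\geq1$ in $\Cc(U)$. By \eqref{gradient} with $Q=(\lambda/\bar c)I$, we also have $PDU\cdot DU\leq2(\Lambda/\lambda)U$. Let $0<\theta<\lambda/(2\Lambda)$, and $\varphi_\eps=(U+\eps)^{1-\theta}/(1-\theta)$ for $\eps\in(0,1)$. Almost everywhere in $\R^d$,
\[
P:D^2\varphi_\eps\;=\;(U+\eps)^{-\theta}\Big(P:D^2U-\theta\,\frac{PDU\cdot DU}{U+\eps}\Big)\;\geq\;\Big(1-\frac{2\theta\Lambda}{\lambda}\Big)(U+\eps)^{-\theta}1_{\Cc(U)}.
\]
Multiply by a nonnegative test function and integrate by parts twice. Since $\varphi_\eps$ is locally bounded uniformly in $\eps$, we find that $U^{-\theta}1_{\Cc(U)}$ is locally integrable.

On a ball of radius $\rho$ centered on $\Gamma(U)$ we have $U\leq K\rho^2/2$. By \eqref{ball}, the integral of $U^{-\theta}1_{\Cc(U)}$ over this ball is at least a constant times $\rho^{d-2\theta}$. Hence $N_U(R,\rho)\leq C\rho^{2\theta-d}$ for $\rho\leq1$. It follows that $\Hc^s(\Gamma(U))=0$ for all $s>d-\lambda/\Lambda$, and we apply Lemma \ref{LemFed}(i). \ep

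\subsection{Rotation invariant operators}

We now consider the following condition at a point $x\in\Gamma$:

\vspace{2mm}

\noindent{\bf (HR)}\quad After a linear change of coordinates in $\R^d$, which may depend on $x$, the set $\{M:F_x(M)\geq0\}$ is invariant under $M\mapsto R\trans MR$ for every orthogonal matrix $R$.

\begin{Remark}
{\rm Condition {\bf (HR)} holds if $\sigma(x,a)=\sigma_0(x)a$, where $A$ is a set of matrices, if $A$, $b$, $f$ are invariant under $a\mapsto Ra$ for all orthogonal $R$, and if $g$ is affine near $x$. It also covers the problem $H(D^2w)=1_{\{w>0\}}$ for every concave uniformly elliptic operator $H$, with $H(0)=0$, which depends only on the eigenvalues of the Hessian. Indeed, solutions are locally $C^{1,1}$, and on any ball of matrices $H$ is the minimum of a compact and rotation invariant family of affine functions. \ep}
\end{Remark}

The next lemma takes the place of the convexity of blow-ups. With $e=DU/|DU|$, it says that the level sets of $U$ have nonnegative mean curvature.

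\begin{Lemma}\label{LemMean}
Assume that {\bf (HR)} holds at $x$. In the coordinates given by {\bf (HR)}, every $U\in\Gc_x$ satisfies
\begin{equation}\label{mean}
\Delta U-\partial^2_{ee}U\;\geq\;0\qquad\mbox{ in }\Cc(U),\mbox{ for all unit vectors }e.
\end{equation}
\end{Lemma}
{\bf Proof.} By {\bf (HR)}, the root $q>0$ of $F_x(q\,e\otimes e)=0$ does not depend on the unit vector $e$. Thus $q\,\Sigma_ae\cdot e\geq c_a$ for all $a$ and $e$, which means that $I/q\in\Qc_x$. Then $e\otimes e/q\in\Qc_x$, and Theorem \ref{ThmReverse} gives
\begin{equation}\label{upper}
\partial^2_{ee}U\;\leq\;q\qquad\mbox{ in }\Cc(U).
\end{equation}
Fix $e$, and choose an action $a$ which is optimal for the matrix $q\,e\otimes e$. Then $c_a=q\mu_0$, where $\mu_0=\Sigma_ae\cdot e>0$. By {\bf (HR)}, we have $(R\Sigma_aR\trans):D^2U\geq c_a$ in $\Cc(U)$ for every orthogonal $R$. We average this inequality over the group of orthogonal matrices which fix $e$. The average of $R\Sigma_aR\trans$ is $\mu_0\,e\otimes e+\mu_1(I-e\otimes e)$, for some $\mu_1>0$. Hence
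\[
\mu_1\big(\Delta U-\partial^2_{ee}U\big)\;\geq\;\mu_0\big(q-\partial^2_{ee}U\big),
\]
and the right side is nonnegative by \eqref{upper}. \ep

\begin{Lemma}\label{LemPer}
Let $U$ be a global solution which satisfies \eqref{mean}. Then $\Gamma(U)$ has locally finite $\Hc^{d-1}$ measure, and $\Hc^{d-1}(\Ec(U))=0$.
\end{Lemma}
{\bf Proof.} Summing \eqref{mean} over an orthonormal basis gives $\Delta U\geq0$. Consider the Lipschitz vector field $V_\eps=DU/\sqrt{|DU|^2+\eps^2}$. Almost everywhere in $\R^d$,
\[
\mathrm{div}\,V_\eps\;=\;\frac{\big(|DU|^2\Delta U-D^2U\,DU\cdot DU\big)+\eps^2\Delta U}{(|DU|^2+\eps^2)^{3/2}}\;\geq\;0.
\]
Let $\zeta\geq0$ be a test function equal to one on $B_{R+1}$, and let $t>0$. Multiply by $\zeta\min(U/t,1)$ and integrate by parts. Since $|V_\eps|\leq1$, we get $t^{-1}\int_{\{U<t\}}\zeta\,DU\cdot V_\eps\leq\int|D\zeta|$. Letting $\eps\to0$,
\begin{equation}\label{coarea}
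\int_{B_{R+1}\cap\{U<t\}}|DU|\;\leq\;C_R\,t.
\end{equation}
Take $t=K\rho^2$, with $\rho\leq1$. A ball of radius $\rho$ centered on $\Gamma(U)\cap B_R$ lies in the domain of integration. By \eqref{ball}, it contributes at least a constant times $\rho^{d+1}$ to \eqref{coarea}. Hence $N_U(R,\rho)\leq C\rho^{1-d}$, which proves the first claim.

We can now apply Theorem \ref{ThmGMT}(ii) to $\Sc(U)$. At $\Hc^{d-1}$-almost every $y\in\Gamma(U)$, the sets $(\Sc(U)-y)/\rho$ converge to the empty set, to $\R^d$, or to a half-space. In the first case $y$ is singular. The second case is excluded by \eqref{ball}. In the third case, any blow-up at $y$ vanishes on a half-space bounded by a hyperplane through the origin, and has the origin on its free boundary. Then $y$ is regular by Lemma \ref{LemHalf}. \ep

\begin{Theorem}\label{ThmIso}
Let $\Gamma'$ be the set of points of $\Gamma$ at which {\bf (HR)} or {\bf (HL)} holds. Then $\Gamma'$ has Hausdorff dimension at most $d-1$, and
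\[
\Hc^{d-1}(\Ec\cap\Gamma')\;=\;0.
\]
Thus, at $\Hc^{d-1}$-almost every $x\in\Gamma'$, either $\Gamma$ is a $C^{1,\beta}$ hypersurface near $x$, or the stopping region has lower density zero at $x$.
\end{Theorem}
{\bf Proof.} Let $x\in\Gamma'$ and $U\in\Gc_x$. Inequality \eqref{mean} holds in suitable linear coordinates: by Lemma \ref{LemMean} under {\bf (HR)}, and by convexity of $U$ under {\bf (HL)}. The conclusions of Lemma \ref{LemPer} do not depend on the choice of linear coordinates. So $\Hc^s(\Gamma(U))=0$ for $s>d-1$, and $\Hc^{d-1}(\Ec(U))=0$. Lemma \ref{LemFed} and Remark \ref{RemDens} give the result. \ep

\section{Regularity at the stopping time}

We return to a general game. Let $W$ be a $d$-dimensional Brownian motion on some filtered probability space, and let $\alpha$ be any progressively measurable process with values in $A$. For $x\in\Cc$, consider the state process and the time at which the stopper acts:
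\[
dX_t=b(X_t,\alpha_t)dt+\sigma(X_t,\alpha_t)dW_t,\quad X_0=x,\qquad\tau=\inf\{t\geq0:X_t\notin\Cc\}.
\]
Our aim is to show that $X_\tau$ avoids $\Ec$. The first step is a topological property of exceptional points.

\begin{Lemma}\label{LemSep}
Let $U$ be a global solution, and let $Z\subset\Ec(U)$ be a nonempty closed subset of $\R^d$. Then every connected component of $\R^d\setminus Z$ meets the interior of $\Sc(U)$.
\end{Lemma}
{\bf Proof.} By Remark \ref{RemDens}, $|\Sc(U)|>0$. Since $|\Gamma(U)|=0$, the set $\Sc(U)$ has an interior point $z$. Suppose that a component $G$ of $\R^d\setminus Z$ does not meet the interior of $\Sc(U)$. Then $z\notin\overline G$, and $\Cc(U)\cap G$ is dense in $G$. Let $y_0$ be a point of $\overline G$ nearest to $z$, and set $e=(y_0-z)/|y_0-z|$. We have $y_0\in\partial G\subset Z$.

Since $U=0$ on $\partial G$, Remark \ref{RemComp} shows that $U_1=U1_G$ and $U_2=U-U_1$ are global solutions. Moreover $y_0\in\Gamma(U_1)$, and $U_1$ vanishes on the ball of center $z$ and radius $|y_0-z|$. Rescale $U_1$ and $U_2$ at $y_0$ along a common sequence $\rho_k\to0$, with limits $\bar U_1$ and $\bar U_2$. By Lemmas \ref{LemCompact}(i) and \ref{LemHalf}, $\bar U_1(y)=\frac q2(y\cdot e)_+^2$. As $\bar U_1\bar U_2=0$, the function $\bar U_2$ vanishes on $\{y\cdot e\geq0\}$.

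Lemma \ref{LemHalf} leaves two cases. If $\bar U_2$ vanishes near the origin, then $y_0$ is a regular point of $U$. Otherwise $\bar U_2(y)=\frac q2(-y\cdot e)_+^2$, so that $\bar U_1+\bar U_2$ is a polynomial and $y_0$ is singular. Both cases contradict $y_0\in\Ec(U)$. \ep

\vspace{3mm}

Fix $\delta>0$ such that $E_\delta\neq\emptyset$. A \emph{chain of length $n$ from $x$} consists of a radius $s\in(0,1]$ and points $z_1,\ldots,z_n$ such that, for all $j$,
\[
x\in B_s(z_1),\qquad|z_{j+1}-z_j|\leq s/2,\qquad B_{2s}(z_j)\subset\Oc\setminus E_\delta,\qquad B_s(z_n)\subset\Sc.
\]

\begin{Lemma}\label{LemChain}
There exist $n_0$ and $\rho_0>0$ such that, from every $x$ with $0<\dist(x,E_\delta)\leq\rho_0$, there is a chain of length at most $n_0$.
\end{Lemma}
{\bf Proof.} Otherwise there are points $x_k$, with $0<\rho_k:=\dist(x_k,E_\delta)\to0$, from which there is no chain of length at most $k$. Let $x_k'\in E_\delta$ be nearest to $x_k$. Along a subsequence, $x_k'$ converges, $w_k=w_{x_k',\rho_k}$ converges to a global solution $U$, and $(x_k-x_k')/\rho_k$ converges to a unit vector $e$. Let $Z$ be the closed set of limit points of the sets $(E_\delta-x_k')/\rho_k$. It contains $0$, it does not contain $e$, and it lies in $\Ec(U)$ by Lemma \ref{LemStab}.

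By Lemma \ref{LemSep}, a path in $\R^d\setminus Z$ joins $e$ to an interior point of $\Sc(U)$. So we can find $s>0$ and points $z_1=e,z_2,\ldots,z_n$, with $|z_{j+1}-z_j|\leq s/2$, such that the balls $\overline B_{2s}(z_j)$ do not meet $Z$ and $\overline B_s(z_n)$ lies in the interior of $\Sc(U)$. For large $k$, these balls do not meet $(E_\delta-x_k')/\rho_k$, and $B_s(z_n)\subset\Sc(w_k)$ by Lemma \ref{LemCompact}(ii). Scaling back gives a chain of length $n$ from $x_k$, which is a contradiction for $k\geq n$. \ep

\begin{Theorem}\label{ThmProba}
For every $x\in\Cc$ and every control $\alpha$,
\[
\P\big[\tau<\infty,\;X_\tau\in\Ec\big]\;=\;0.
\]
Thus, almost surely on $\{\tau<\infty,\,X_\tau\in\Oc\}$, either $\Gamma$ is a $C^{1,\beta}$ hypersurface near $X_\tau$, or the stopping region has lower density zero at $X_\tau$.
\end{Theorem}
{\bf Proof.} \emph{Step 1. Following a chain.} Choose $\ell>0$ with $(\ell+2)\lambda\geq d\Lambda+2\sup|b|$. Then $\Lc^a|\cdot-z|^{-\ell}\geq0$ in $B_2(z)\setminus\{z\}$, for all $a$ and $z$. Suppose that $X$ is in $\overline B_s(z)$ at some stopping time, with $s\leq1$. By {\bf (HE)}, it leaves $B_{2s}(z)$ almost surely. By optional sampling, the conditional probability that it first visits $\overline B_{s/2}(z)$ is at least
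\[
p_0\;:=\;\frac{1-2^{-\ell}}{2^\ell-2^{-\ell}}\;>\;0.
\]
Along a chain we have $\overline B_{s/2}(z_j)\subset\overline B_s(z_{j+1})$. So, from the first ball of a chain of length at most $n_0$, the process enters $\Sc$ without having touched $E_\delta$ with conditional probability at least $p=p_0^{n_0}$.

\vspace{1mm}

\noindent\emph{Step 2. Conclusion.} Fix $T>0$ and $\delta$, and let $\tau_k=\inf\{t:\dist(X_t,E_\delta)\leq1/k\}$, where $1/k$ is smaller than $\rho_0$ and than $\dist(x,E_\delta)$. By continuity of the paths, the events $\Omega_k=\{\tau_k<\tau,\;\tau_k\leq T\}$ decrease to
\[
\Omega_\infty\;=\;\{\tau\leq T,\;X_\tau\in E_\delta\}.
\]
On $\Omega_k$, the point $X_{\tau_k}$ belongs to the compact set $\{\dist(\cdot,E_\delta)=1/k\}$. By Lemma \ref{LemChain}, this set is covered by the first balls of finitely many chains of length at most $n_0$. If after $\tau_k$ the process enters $\Sc$ without having touched $E_\delta$, then $X_\tau\notin E_\delta$. Step 1 therefore gives
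\[
\P[\Omega_\infty]\;\leq\;(1-p)\,\P[\Omega_k].
\]
Letting $k\to\infty$, we obtain $\P[\Omega_\infty]=0$. It remains to take $T=n$ and $\delta=1/n$, and let $n\to\infty$. \ep

\section{Conclusion}

For the concave obstacle problem of a controller-and-stopper game, we have obtained Caffarelli's alternative at every point under {\bf (HL)}, at $\Hc^{d-1}$-almost every point under {\bf (HR)}, and almost surely at the stopping time in general. For an arbitrary set of actions, we do not claim that the exceptional set is empty, and our bound on the dimension is $d-\lambda/\Lambda$ rather than $d-1$. The proof of Lemma \ref{LemMean} uses that the reverse inequality is attained by the half-space solution of every direction, and this fails for general sets of actions. We have also restricted ourselves to stationary, uniformly elliptic games. The finite horizon and the degenerate diffusions allowed in \cite{ccp15} are not covered here.

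\appendix

\section*{Appendices}

\section{Classical results}

The first statement gathers the Krylov-Safonov Harnack inequality and the strong maximum principle, see \cite{cafcab95} and, for gradient terms, \cite{tru88}.

\begin{Theorem}\label{ThmKS}
Let $\rho\leq1$, and let $\psi\geq0$ be continuous in $B_{2\rho}$, with
\[
\Mc^-(D^2\psi)-L|D\psi|\leq m,\qquad\Mc^+(D^2\psi)+L|D\psi|\geq-m
\]
in the viscosity sense. Then $\sup_{B_\rho}\psi\leq C(\inf_{B_\rho}\psi+m\rho^2)$, where $C=C(d,\lambda,\Lambda,L)$. Moreover, a continuous viscosity solution to $\Mc^+(D^2\psi)\geq0$ in a connected open set which attains its supremum is constant.
\end{Theorem}

Next is the Evans-Krylov theorem with variable coefficients, see \cite{saf89}, \cite{cafcab95}. Its last assertion follows by scaling, since a $C^{1,1}$ function which solves the equation a.e. is a viscosity solution.

\begin{Theorem}\label{ThmEK}
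Let $\Sigma$, $b$, $c$ be bounded and Lipschitz in $x$ uniformly in $a$, with $\lambda I\leq\Sigma\leq\Lambda I$. A bounded continuous viscosity solution to $\min_a[\Lc^aw-rw-c]=0$ in a ball of radius $\rho\leq1$ is locally of class $C^{2,\beta}$. In the concentric ball of radius $\rho/2$, it satisfies
\[
\rho|Dw|+\rho^2|D^2w|+\rho^{2+\beta}[D^2w]_\beta\;\leq\;C\big(\sup|w|+\rho^2\big),
\]
where $\beta\in(0,1)$ and $C$ depend only on $d$, $r$ and the bounds on the coefficients. If $F$ is as in \eqref{frozenintro}, and a function $U$ with Lipschitz gradient solves $F(D^2U)=0$ a.e. in $\R^d$, then $U$ is a quadratic polynomial.
\end{Theorem}

The following facts on the linear obstacle problem are due to Caffarelli \cite{caf77}, \cite{caf98}, see also \cite{psu12}. One reduces to $Q=I$ by a linear change of coordinates.

\begin{Theorem}\label{ThmCaf}
Let $Q$ be positive definite. Let $U\geq0$ have a Lipschitz gradient, vanish at some point, and solve $Q:D^2U=1_{\{U>0\}}$ a.e. in $\R^d$. Then $U$ is convex. At each point of $\Gamma(U)$ where $\Sc(U)$ has positive lower density, the blow-ups of $U$ are half-space solutions.
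\end{Theorem}

Finally, we use two results of geometric measure theory, see \cite[2.10.19]{fed69} and \cite[Section 3.5]{afp00}. Here $\Hc^s_\infty$ denotes the Hausdorff content.

\begin{Theorem}\label{ThmGMT}
{\rm(i)} If $E\subset\R^d$ and $\Hc^s(E)>0$, then $\limsup_{\rho\to0}\rho^{-s}\Hc^s_\infty(E\cap\overline B_\rho(x))>0$ for some $x\in E$.

\noindent{\rm(ii)} If $S$ is closed and $\partial S$ has locally finite $\Hc^{d-1}$ measure, then $S$ has locally finite perimeter. For $\Hc^{d-1}$-almost every $y$, the sets $(S-y)/\rho$ converge in $L^1_{loc}$, as $\rho\to0$, to the empty set, to $\R^d$, or to a half-space with the origin on its boundary.
\end{Theorem}

\section{Regularity of flat boundaries}

We follow Caffarelli's method of directional monotonicity \cite{caf98}, with the auxiliary function $|Dw|^2$ used in Section 4 of \cite{figsha14}. Our operator need not be differentiable, so we double the variables instead of differentiating the equation.

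\begin{Lemma}\label{LemMon}
There is a universal $\eps_1>0$ with the following property. Let $w$ be a solution of class $\eta$ in $B_2$ which vanishes at some point, and let $\xi\in\R^d$ satisfy $\eta(1+|\xi|)\leq\eps_1$. If $\Psi:=\frac12|Dw|^2-\xi\cdot Dw\leq\eps_1$ in $B_1$, then $\Psi\leq0$ in $B_{1/2}$.
\end{Lemma}
{\bf Proof.} Suppose that $\Psi(x_0)>0$ for some $x_0\in B_{1/2}$. Note that $|Dw|\leq4K$ in $B_2$. For small $h>0$, we maximize
\[
\Theta_h(x,p)\;=\;\frac{w(x+hp)-w(x)}h-\frac12|p+\xi|^2-4\eps_1|x-x_0|^2
\]
over $|x-x_0|\leq1/2$ and $|p|\leq4K+|\xi|+1$. As $h\to0$, $\Theta_h$ converges uniformly. The maximum in $p$ of the limit is attained only at $p=Dw(x)-\xi$, and equals $\Psi(x)-4\eps_1|x-x_0|^2$. This function is positive at $x_0$, and nonpositive on $\Sc(w)$ and on $\partial B_{1/2}(x_0)$. So for small $h$, a maximum point $(x,p)$ of $\Theta_h$ is interior, and both $x$ and $y=x+hp$ lie in $\Cc(w)$.

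Set $M=D^2w(x)$ and $N=D^2w(y)$. In the variables $(x,y)$, the second order condition reads
\[
N\zeta'\cdot\zeta'-M\zeta\cdot\zeta-h^{-1}|\zeta'-\zeta|^2\;\leq\;8\eps_1h|\zeta|^2,\qquad\zeta,\zeta'\in\R^d.
\]
The choice $\zeta'=\zeta+hN\zeta$ gives $N-M+hN^2+h^2N^3\leq8\eps_1hI$. If $hK\leq1/2$, it follows that $N-M\leq h(8\eps_1I-N^2/2)$. Let $a$ be optimal in \eqref{eqw} at $x$. Then
\begin{align*}
0&\;\leq\;\big[\Sigma(y,a):N-\gamma(y,a)\big]-\big[\Sigma(x,a):M-\gamma(x,a)\big]\\
&\;\leq\;\Sigma(x,a):(N-M)+C\eta h|p|\;\leq\;h\Big(C\eps_1-\frac\lambda2\tr N^2\Big),
\end{align*}
with $C$ universal. On the other hand, $\Sigma(y,a'):N\geq1/K$ for an action $a'$ which maximizes $\gamma(y,\cdot)$. So $\tr N^2\geq1/(d\Lambda^2K^2)$, and we get a contradiction when $\eps_1$ is small. \ep

\begin{Theorem}\label{ThmFlat}
There are universal constants $\eps_0,\beta>0$ with the following property. Let $w$ be a solution of class $\eta\leq\eps_0$ in $B_2$, and assume that $|w(y)-\frac q2(y\cdot e)_+^2|\leq\eps_0$ in $B_2$, where $0<q\leq K$ and $|e|=1$. Then every $z\in\Gamma(w)\cap B_{1/4}$ is regular, and near $z$ the set $\Cc(w)$ is the epigraph of a $C^{1,\beta}$ function.
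\end{Theorem}
{\bf Proof.} \emph{Step 1. Lipschitz regularity.} Take $e=e_d$, and fix $z\in\Gamma(w)\cap B_{1/4}$. Let $\xi$ be a unit vector with $\xi_d\geq1/2$. The function $w^0(y)=\frac q2(y_d)_+^2$ satisfies $\frac12|Dw^0|^2\leq K\xi\cdot Dw^0$ in $B_1$. By interpolation, $|Dw-Dw^0|\leq C\sqrt{\eps_0}$ in $B_1$. For small $\eps_0$, Lemma \ref{LemMon} applied with the vector $K\xi$ gives $\partial_\xi w\geq0$ in $B_{1/2}$. Hence $|\partial_iw|\leq\partial_dw$ in $B_{1/2}$ for $i<d$, and in $B_{1/8}(z)$ the set $\Cc(w)$ is the epigraph of a $1$-Lipschitz function.

\vspace{1mm}

\noindent\emph{Step 2. Decay of the oscillation.} Fix $i<d$, and let $\rho_j=16^{-j}/64$. We claim that there are a universal $\theta\in[1/2,1)$ and nested intervals $[m_j,m_j+2\theta^j]\subset[-1,1]$ such that
\begin{equation}\label{osc}
m_j\,\partial_dw\;\leq\;\partial_iw\;\leq\;(m_j+2\theta^j)\,\partial_dw\qquad\mbox{ in }B_{8\rho_j}(z).
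\end{equation}
The case $j=0$ is Step 1. Assume \eqref{osc}, and consider $\tilde w=w_{z,\rho_j}$, which is of class $\eps_0\theta^j$. The functions
\[
\psi_1=\frac{\partial_i\tilde w-m_j\partial_d\tilde w}{2\theta^j},\qquad\psi_2=\partial_d\tilde w-\psi_1
\]
are nonnegative in $B_8$. They are derivatives of $\tilde w$ along vectors of length at most $\theta^{-j}$, so they satisfy \eqref{deriv} with right sides $\mp C\eps_0$. By \eqref{ball} and Step 1, there is a point of $B_1$, at distance at least $\kappa$ from $\Sc(\tilde w)$, where $\partial_d\tilde w\geq\kappa/\sqrt d$. One of $\psi_1,\psi_2$, say $\psi$, is at least $\kappa/(2\sqrt d)$ at that point.

Fix $\delta_1\in(0,\kappa)$ with $K^2\delta_1^2\leq\eps_1$, and let $G$ be the set of points of $B_1$ at distance at least $\delta_1$ from $\Sc(\tilde w)$. Since $\Cc(\tilde w)$ is a $1$-Lipschitz epigraph in $B_8$, any two points of $G$ are joined by a Harnack chain of universal length. By Theorem \ref{ThmKS}, we get $\psi\geq\kappa_1$ on $G$ for a universal $\kappa_1>0$, provided that $\eps_0$ is small. Put $L=K^2/\kappa_1$ and $\kappa_2=\min\{1/2,\eps_1/(2LK)\}$. We have $|D\tilde w|\leq K$ in $B_1$, and $|D\tilde w|\leq K\delta_1$ in $B_1\setminus G$. Therefore
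\[
\tfrac12|D\tilde w|^2-L(\psi-\kappa_2\,\partial_d\tilde w)\;\leq\;\eps_1\qquad\mbox{ in }B_1.
\]
If $\eps_0(1+2L)\leq\eps_1$, then Lemma \ref{LemMon} gives $\psi\geq\kappa_2\,\partial_d\tilde w$ in $B_{1/2}$. This is \eqref{osc} at rank $j+1$, with $\theta=1-\kappa_2$.

\vspace{1mm}

\noindent\emph{Step 3. Conclusion.} Define $\beta$ by $16^{-\beta}=\theta$. By \eqref{osc} for all $i<d$, there is a vector $n(z)$, with last coordinate one, such that
\[
|Dw-n(z)\,\partial_dw|\;\leq\;C\rho^\beta\,\partial_dw\qquad\mbox{ in }B_\rho(z),\quad\rho\leq1/8.
\]
So any blow-up at $z$ is a nondecreasing function of $y\cdot n(z)$. It is a half-space solution by Lemma \ref{LemHalf}, and $z$ is regular. Moreover, $w$ is nondecreasing in $B_\rho(z)$ along every unit vector $\xi$ with $\xi\cdot n(z)\geq C\rho^\beta$. Hence $\Gamma(w)\cap B_\rho(z)$ lies within distance $C\rho^{1+\beta}$ of a hyperplane through $z$. This holds for all $z\in\Gamma(w)\cap B_{1/4}$, and so the Lipschitz graph of Step 1 is of class $C^{1,\beta}$ in $B_{1/4}$. \ep

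\end{document}
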